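\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Weyl asymptotics for quantized differentials]{Quantized differentials on limit sets and Julia sets: Weyl asymptotics and measurability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be the Riemann map of a simply connected domain whose boundary has Hausdorff dimension $p>1$, and let $dZ=[F,Z]$ be its quantized differential. Under a conformal self-similarity assumption on the boundary, we prove that the singular values of $dZ$ obey a Weyl law:
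\[
\lim_{n\to\infty}n\,s_n(dZ)^p=c\in(0,\infty).
\]
Consequently $|dZ|^p$ is measurable in the sense of Connes, and the constant in the Connes--Sullivan trace formula is positive and independent of the Dixmier trace. The assumption holds for all finitely generated non-Fuchsian quasi-Fuchsian groups, with or without cusps, and for a class of connected Julia sets containing those of all semihyperbolic polynomials, other than circles and segments.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $\Omega$ be a simply connected domain in the Riemann sphere whose boundary $X=\partial\Omega$ is a locally connected continuum in $\CC$. A conformal map $Z$ of the unit disc $\DD$ onto $\Omega$ extends continuously to the unit circle $\TT$, and so acts on $L^2(\TT)$ by multiplication. Let $P$ be the orthogonal projection onto the Hardy space and $F=2P-1$. The \emph{quantized differential} of $Z$ is the compact operator
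\[
dZ=[F,Z].
\]
Write $s_1(dZ)\ge s_2(dZ)\ge\cdots$ for its singular values, and
\[
\rho(x)=\#\{n:\ s_n(dZ)\ge 1/x\},\qquad x>0,
\]
for their \emph{counting function}. If $\Omega$ is bounded and $Z=\sum b_n\zeta^n$, the numbers $\frac12s_n(dZ)$ are the singular values of the Hankel matrix $(b_{j+k+1})_{j,k\ge0}$. By the Adamyan--Arov--Krein theorem, they measure how well $Z$ can be approximated by rational functions; see \cite{Pe}.

On $\RR^d$ with $d\ge2$, the quantized differential of a Sobolev function satisfies a Weyl law \cite{FSZ}. The circle behaves differently. By Peller's theorem \cite{Pe}, the singular values decay faster than any power when $X$ is a smooth curve, and a power law can only come from roughness of the boundary. Connes and Sullivan \cite[Chapter IV.3]{C} discovered that for the limit set $X$ of a quasi-Fuchsian group, the relevant power is the Hausdorff dimension $p$ of $X$, and that
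\begin{equation}\label{eqCS}
\Tr_\omega\big(f(Z)|dZ|^p\big)=c_\omega\int_X f\,d\nu\qquad\text{for }f\in C(X).
\end{equation}
Here $\Tr_\omega$ is a Dixmier trace and $\nu$ is the $p$-conformal probability measure on $X$. A complete proof, for groups without parabolic elements, was given in 2017 by Connes, Sukochev and Zanin \cite{CSZ}. Together with McDonald \cite{CMSZ}, they then treated the Julia sets of quadratic polynomials in the main cardioid.

These proofs show that the left side of \eqref{eqCS} defines a conformal measure, and then use the uniqueness of such a measure. This does not determine the total mass. The constant $c_\omega$ is allowed to depend on the trace, and its positivity is obtained for a special class of traces. The dependence is a real possibility: Gimperlein and Goffeng \cite{GG} constructed non-measurable Hankel operators from H\"older symbols. \emph{Is $|dZ|^p$ measurable, that is, is $c_\omega$ independent of $\omega$? More strongly, do the singular values themselves satisfy a Weyl law?} To our knowledge, both questions have remained open in the settings of \cite{CSZ} and \cite{CMSZ}.

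We answer both affirmatively. We prove that there is $c\in(0,\infty)$ such that
\begin{equation}\label{eqmain}
\rho(x)=c\,x^p+o(x^p)\qquad\text{as }x\to+\infty,
\end{equation}
and that \eqref{eqCS} holds with $c_\omega=c$ for every Dixmier trace (Theorem \ref{thm-main} and Corollary \ref{cor-trace}). This applies whenever $p=\dim_HX>1$ and one of the following holds (Theorems \ref{thm-group} and \ref{thm-julia}).

\medskip

1. $\Omega$ is a simply connected invariant component of a geometrically finite Kleinian group. In particular, quasi-Fuchsian groups with cusps are allowed.

2. $\Omega$ is a simply connected, completely invariant attracting basin of a topological Collet--Eckmann rational map, and $X$ is not contained in the closure of the postcritical set. This includes the basin of infinity of every hyperbolic, subhyperbolic or semihyperbolic polynomial with connected Julia set.

\medskip

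The boundary need not be a Jordan curve. The restriction $p>1$ only removes circles among quasi-Fuchsian limit sets \cite{BJ}, and circles and segments among connected polynomial Julia sets \cite{Zd}. We obtain neither a closed formula for $c$ nor a rate of convergence.

The plan of the proof is taken from the work of Gu and Qiu \cite{GQ} on Laplacians in domains with graph-directed boundary, which builds on Kigami and Lapidus \cite{KL}. They cut the domain into rescaled copies of finitely many model pieces, control the cost of cutting by Dirichlet--Neumann bracketing, and solve the resulting renewal equation. Three changes are needed here. Since $dZ$ is non-local, we replace bracketing by the pinching inequality for Riesz means of singular values. Since the copies are only conformal, we absorb their distortion into Schur multipliers. Since we assume no finite Markov partition, we work with a renewal inequality, and treat it as in Feller's proof of the renewal theorem \cite[Chapter XI]{Fe}, through a theorem of Choquet--Deny type.

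Some of the ingredients have precedents. Renewal theory for conformal dynamics goes back to Lalley \cite{La}. Asymptotic additivity for Hankel operators with disjoint singular supports is due to Pushnitski and Yafaev \cite{PY}. Riesz means are combined with renewal theory for Kre\u{\i}n--Feller operators in the recent preprint \cite{KF}.

\medskip

Section \ref{sec2} collects facts about singular values and recalls the known trace theorems. Section \ref{sec3} introduces our condition on the boundary. Section \ref{sec4} states the main theorem and proves the cutting and rescaling estimates, and Section \ref{sec5} completes the proof. The condition is verified for Kleinian groups and rational maps in Section \ref{sec6}. The Choquet--Deny theorem is proved in the appendix, Section \ref{sec7}.

\section{Preliminaries}\label{sec2}

We write $B(x,r)$ for an open Euclidean disc, $dA$ for area, and $\delta(z)=\dist(z,X)$. The letter $C$ stands for positive constants that may change from line to line. We use Koebe's theorem in the following form. If $g$ is holomorphic and injective on $B(x,r)$, then
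\begin{equation}\label{eqKoebe}
g(B(x,r))\supset B\big(g(x),\tfrac14r|g'(x)|\big),\qquad \frac1{12}\le\Big|\frac{g'(y)}{g'(x)}\Big|\le12\quad\text{for }y\in B(x,r/2),
\end{equation}
and the last ratio is $1+O(\varepsilon)$ on $B(x,\varepsilon r)$, with an absolute constant, for $\varepsilon\le\frac12$.

Give $\TT$ its normalized length measure. Let $K$ be the integral operator on $L^2(\TT)$ with kernel
\[
k(\zeta,w)=\frac{Z(\zeta)-Z(w)}{\zeta-w}.
\]
It is Hilbert--Schmidt, as the proof of Lemma \ref{lem-cut} will show. Cauchy's formula for $P$ gives
\begin{equation}\label{eqdZ}
dZ=2KM,
\end{equation}
where $M$ is multiplication by the variable $w$. Precomposing $Z$ with a M\"obius map preserving $\TT$ changes $K$ only by a unitary change of variables and by unimodular factors on both sides. So the choice of the Riemann map does not matter, and we assume that $Z(0)=\infty$ if $\infty\in\Omega$. For Borel sets $A\subset\TT$ and $E\subset\CC$, put
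\[
K_A=1_AK1_A,\qquad E^*=\{\zeta\in\TT:\ Z(\zeta)\in E\}.
\]

Let $\mathcal L_{p,\infty}$ be the ideal of compact operators with $s_n=O(n^{-1/p})$. A \emph{Dixmier trace} is a positive trace on $\mathcal L_{1,\infty}$ given on positive operators by a generalized limit of $\frac1{\log N}\sum_{n\le N}s_n$. An operator is \emph{measurable} if all Dixmier traces agree on it \cite{C}. For comparison we record the earlier results; they are not used in our proofs.

\begin{theorem}[Connes--Sukochev--Zanin \cite{CSZ}, Connes--McDonald--Sukochev--Zanin \cite{CMSZ}]\label{thm-known}
Let $\Omega$ be a component of a finitely generated quasi-Fuchsian group without parabolic elements, or the basin of infinity of a quadratic polynomial in the main cardioid, and suppose $p=\dim_HX>1$. Then $dZ\in\mathcal L_{p,\infty}$. For every continuous Hermitian trace $\varphi$ on $\mathcal L_{1,\infty}$ there is a constant $c_\varphi$ with $\varphi(f(Z)|dZ|^p)=c_\varphi\int f\,d\nu$ for all $f\in C(X)$. The constant is positive for Dixmier traces whose generalized limit has an additional invariance property.
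\end{theorem}

For a compact operator $T$, define its \emph{Riesz mean} by
\begin{equation}\label{eqR}
\cR(T)=\sum_{n\ge1}\big(s_n(T)-1\big)_+=\max_{m\ge0}\Big(\sum_{n\le m}s_n(T)-m\Big).
\end{equation}
We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms.

\begin{lemma}\label{lem-R}
(1). $\cR$ is convex, and $\cR(T_1+T_2)\le\|T_1\|_1+\frac14\|T_2\|_2^2$.

(2). If $P_1,\ldots,P_m$ are mutually orthogonal projections, then $\cR(T)\ge\sum_i\cR(P_iTP_i)$.

(3). If $\|a_j\|,\|b_j\|\le1$ and $\sum_j|c_j|\le\mu$, then $\cR(\sum_jc_ja_jTb_j)\le\cR(\mu T)$.
\end{lemma}

\begin{proof}
The sums $\sum_{n\le m}s_n(T)$ are the Ky Fan norms. They do not increase under multiplication by contractions or under the pinching $T\mapsto\sum P_iTP_i$; see \cite{GK}. By \eqref{eqR}, this gives convexity, (2), (3), and $\cR(T_1+T_2)\le\|T_1\|_1+\cR(T_2)$. Finally, $(s-1)_+\le s^2/4$.
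\end{proof}

We call a function $\sum_jc_ja_j(\zeta)b_j(w)$ with $|a_j|,|b_j|\le1$ and $\sum|c_j|\le\mu$ a \emph{multiplier of norm at most $\mu$}. Part (3) applies when a kernel is multiplied by such a function.

\section{Boundary conformal symmetry condition}\label{sec3}

A \emph{local symmetry} of $\Omega$ is an injective holomorphic map $g:U\to\CC$, with $U\subset\CC$ open, such that $g(U\cap\Omega)=g(U)\cap\Omega$. It follows that $g(U\cap X)=g(U)\cap X$.

Fix $p\in(1,2)$ and a Borel probability measure $\nu$ with support $X$. Let $\cG$ be the set of local symmetries $g:U\to\CC$ such that
\begin{equation}\label{eqconf}
\nu(g(E))=\int_E|g'|^p\,d\nu\qquad\text{for all Borel }E\subset U.
\end{equation}
This set is closed under restriction, inversion and composition. For $r,a>0$, let $X(r,a)$ be the set of $x\in X$ for which some $g\in\cG$ is defined near $\overline{B(x,r)}$ and satisfies $r|g'(x)|>a$. It is relatively open in $X$, and consists of the points at which scale $r$ can be magnified to a definite size.

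\medskip

\noindent\textbf{BCS}: \emph{we say that $(\Omega,p,\nu)$ satisfies the boundary conformal symmetry condition if the following hold.}

\smallskip
(B1) \emph{There is $C_0$ such that for every bounded open $U\subset\CC$,}
\[
\limsup_{r\to0}\ r^{p-2}\operatorname{Area}\{z\in\Omega\cap U:\ \delta(z)<r\}\le C_0\,\nu(\overline U).
\]

(B2) \emph{For every $\varepsilon>0$ there is $a>0$ such that $\nu(X(r,a))\ge1-\varepsilon$ for all sufficiently small $r$.}

\smallskip
(B3) \emph{There are points $x_j\in X$, each with dense $\cG$-orbit in $X$, and maps $\gamma_j\in\cG$ fixing $x_j$, such that the numbers $\log|\gamma_j'(x_j)|$ generate a dense subgroup of $\RR$.}

\medskip

\noindent\textbf{Remark.} \emph{Condition (B1) is only an upper bound for the inner Minkowski content. Condition (B2) takes the place of the finite directed graph in \cite{GQ}; its exceptional set leaves room for cusps and critical points. Condition (B3) expresses irreducibility and the non-lattice property.}

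\begin{lemma}\label{lem-geom}
Let $x\in X$ and let $g\in\cG$ be defined on $B(x,r)$. Then $\nu(B(x,r/2))\le12^p|g'(x)|^{-p}$. If $2r<\diam X$, then $r|g'(x)|\le4\diam X$. Under (B2), the measure $\nu$ has no atoms.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eqKoebe} and \eqref{eqconf}. If $r|g'(x)|>4\diam X$, then $g(B(x,r))\supset X$. Hence $X\cap B(x,r)=g^{-1}(X)$ is compact and open in $X$. Since $X$ is connected, it lies in $B(x,r)$, which proves the second bound. By (B2), an atom would belong to $X(r,a)$ for some $a$ and all small $r$, contrary to the first bound.
\end{proof}

A bounded Borel set $E\subset\CC$ is \emph{regular} if $\nu(\partial E)=0$. We fix a translate of the grid of half-open dyadic squares in which every square is regular. Almost every translate has this property.

\section{Weyl asymptotics: cutting and rescaling}\label{sec4}

In this section and the next, $(\Omega,p,\nu)$ satisfies BCS. For a Borel set $E\subset\CC$, let $\rho^E(x)$ be the number of singular values of $1_{E^*}\,dZ\,1_{E^*}$ that are at least $1/x$. Thus $\rho^E=\rho$ if $E\supset X$. Our main result is the following.

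\begin{theorem}\label{thm-main}
There is $c\in(0,\infty)$ such that for every regular set $E$,
\[
\rho^E(x)=c\,\nu(E)\,x^p+o(x^p)\qquad\text{as }x\to+\infty.
\]
In particular, $n\,s_n(dZ)^p\to c$.
\end{theorem}

\begin{corollary}\label{cor-trace}
For every $f\in C(X)$, the operator $f(Z)|dZ|^p$ is measurable, and every Dixmier trace satisfies
\[
\Tr_\omega\big(f(Z)|dZ|^p\big)=c\int_Xf\,d\nu.
\]
\end{corollary}

The proofs are given in Section \ref{sec5}. We first estimate the interaction between two parts of the circle. The decomposition into rank one operators used below is a standard device for Hankel operators; compare \cite[Chapter 6]{Pe}.

\begin{lemma}\label{lem-cut}
There is $C_1$ such that for all Borel sets $A,B\subset\TT$,
\[
\limsup_{\lambda\to+\infty}\lambda^{-p}\,\cR(\lambda\,1_AK1_B)\le C_1\,\nu\big(Z(\overline A\cap\overline B)\big).
\]
\end{lemma}

\begin{proof}
For $v\in L^2(\DD,dA)$, let $H_v$ be the operator with kernel $\sum_{j,l\ge0}a_{j+l}\zeta^jw^l$, where $a_n=\frac1\pi\int v(\eta)\bar\eta^n\,dA$. Bessel's inequality gives
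\begin{equation}\label{eqHS}
\|H_v\|_2^2=\sum_{n\ge0}(n+1)|a_n|^2\le\frac1\pi\int|v|^2\,dA.
\end{equation}
Put $e_\eta(\zeta)=(1-\bar\eta\zeta)^{-1}$. Then $\|e_\eta\|^2=(1-|\eta|^2)^{-1}$, and $|e_\eta(\zeta)|=|\zeta-\eta|^{-1}$ on $\TT$. For compactly supported $v$, the kernel of $H_v$ is $\frac1\pi\int v(\eta)e_\eta(\zeta)e_\eta(w)\,dA$. Hence
\begin{equation}\label{eqS1}
\|1_AH_v1_B\|_1\le\frac1\pi\int|v(\eta)|\,\|1_Ae_\eta\|\,\|1_Be_\eta\|\,dA,
\end{equation}
and this extends to all $v\in L^2$ by truncation.

Write $Z=\alpha/\eta+Z_0$ with $Z_0$ holomorphic in $\DD$, and let $S=\{\frac12<|\eta|<1\}$. Since $Z(S)$ has finite area, $Z_0'\in L^2$. Comparing Taylor coefficients, we see that $K-H_{Z_0'}$ has rank at most one. The function $\eta^{-2}1_S$ is orthogonal to all $\eta^n$, $n\ge0$, and the part of $Z_0'$ on $\DD\setminus S$ contributes a trace class operator. Therefore $K-H_{Z'1_S}$ is of trace class.

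Put $d(\eta)=(1-|\eta|^2)|Z'(\eta)|$. The Schwarz lemma, applied to $Z^{-1}$ on the disc $B(Z(\eta),\delta(Z(\eta)))$, gives $d(\eta)\ge\delta(Z(\eta))$. Let $U$ be a bounded open set containing $Z(\overline A\cap\overline B)$, and let $V(r)$ be the area appearing in (B1). Split $S$ into
\[
S_0=\{Z\notin U\},\quad S_1=\{Z\in U,\ \delta(Z)\ge1/\lambda\},\quad S_2=\{Z\in U,\ \delta(Z)<1/\lambda\},
\]
and put $T_i=1_AH_{Z'1_{S_i}}1_B$. Changing variables in \eqref{eqHS} and \eqref{eqS1}, we obtain
\[
\|T_2\|_2^2\le V(1/\lambda),\qquad \|T_1\|_1\le\int_{Z(S_1)}\frac{dA}{\delta}\le\int_{1/\lambda}^\infty\frac{V(r)}{r^2}\,dr.
\]
By (B1) and $p>1$,
\begin{equation}\label{eqT12}
\limsup_{\lambda\to+\infty}\lambda^{-p}\big(\lambda\|T_1\|_1+\lambda^2\|T_2\|_2^2\big)\le\frac{p}{p-1}\,C_0\,\nu(\overline U).
\end{equation}

The operator $T_0$ does not depend on $\lambda$, and we claim that it is of trace class. As $Z$ is continuous on $\overline S$, the closure of $S_0$ misses $\overline A\cap\overline B$. So $\max(\dist(\eta,A),\dist(\eta,B))$ is bounded below on $S_0$. Take $q\in(p,2)$, with conjugate exponent $q'>2$. By \eqref{eqS1} and Young's inequality,
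\[
\|T_0\|_1\le C\int_S\frac{|Z'(\eta)|}{(1-|\eta|^2)^{1/2}}\,dA\le C\int_S\frac{d(\eta)^q+(1-|\eta|^2)^{q'/2}}{(1-|\eta|^2)^2}\,dA.
\]
The second term is integrable since $q'>2$. The integral of the first is at most $\int_{Z(S)}\delta^{q-2}\,dA$, which is finite by (B1) since $q>p$. This proves the claim.

Now apply Lemma \ref{lem-R}(1) and \eqref{eqT12}, and let $U$ shrink to $Z(\overline A\cap\overline B)$.
\end{proof}

For Borel $A\subset\TT$ and $t\in\RR$, define
\[
\psi(A,t)=e^{-pt}\,\cR(e^tK_A).
\]
By Lemma \ref{lem-R}(2), $\psi$ is monotone and superadditive in $A$. By Lemma \ref{lem-cut},
\begin{equation}\label{equpper}
\limsup_{t\to+\infty}\psi(E^*,t)\le C_1\nu(E)\qquad\text{for regular }E.
\end{equation}
The next statement is our substitute for Dirichlet--Neumann bracketing.

\begin{corollary}\label{cor-add}
Let $A$ be the disjoint union of Borel sets $A_1,\ldots,A_m$ with $\nu(Z(\overline{A_i}\cap\overline{A_j}))=0$ for $i\ne j$. Then $s_n(K_A-\sum_iK_{A_i})=o(n^{-1/p})$, and
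\[
0\le\psi(A,t)-\sum_i\psi(A_i,t)\longrightarrow0\qquad\text{as }t\to+\infty.
\]
\end{corollary}

\begin{proof}
Put $T=\sum_iK_{A_i}$ and $T'=K_A-T=\sum_{i\ne j}1_{A_i}K1_{A_j}$. Lemma \ref{lem-cut} and convexity give $\cR(\lambda T')=o(\lambda^p)$. The number of singular values of $T'$ above $2/\lambda$ is at most $\cR(\lambda T')$, which proves the first assertion. For $0<\theta\le\frac12$, two applications of convexity give
\[
\cR(\lambda K_A)\le(1-\theta)\cR\Big(\frac{\lambda T}{1-\theta}\Big)+\theta\,\cR\Big(\frac{\lambda T'}\theta\Big)\le\cR(\lambda T)+\theta\,\cR(2\lambda T)+o(\lambda^p).
\]
Here $\cR(\lambda T)=\sum_i\cR(\lambda K_{A_i})$ and $\cR(2\lambda T)\le\cR(2\lambda K)=O(\lambda^p)$. Divide by $\lambda^p$, let $\lambda\to+\infty$, and then let $\theta\to0$.
\end{proof}

The corollary applies to the sets $E_i^*$ when the $E_i$ are disjoint and regular. Since $\nu$ has no atoms, it also applies when a set is cut by a finite partition $\cI$ of $\TT$ into arcs. Thus
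\begin{equation}\label{eqarcs}
\psi^{\cI}(A,t):=\sum_{I\in\cI}\psi(A\cap I,t)=\psi(A,t)+o(1)\qquad\text{as }t\to+\infty.
\end{equation}

We turn to the effect of a symmetry. It matters that the following inequality has no additive error and that the partition does not depend on $g$.

\begin{lemma}\label{lem-scale}
There are absolute constants $\varepsilon_0,C_2>0$ with the following property. Given $\sigma>0$ and $0<\varepsilon\le\varepsilon_0$, there is a finite partition $\cI$ of $\TT$ into arcs such that, for every $z_0\in X$, every local symmetry $g$ defined on $B(z_0,\sigma)$, every Borel set $E\subset B(z_0,\varepsilon\sigma)$ and every $t\in\RR$,
\[
\psi\big(g(E)^*,t\big)\ge\kappa^p\,\psi^{\cI}(E^*,t+\log\kappa),\qquad\text{where }\kappa=(1-C_2\varepsilon)|g'(z_0)|.
\]
\end{lemma}

\begin{proof}
For an injective holomorphic function $\phi$ on $\DD$, consider
\[
M_\phi(x,y)=\frac{\phi'(0)(x-y)}{\phi(x)-\phi(y)},\qquad N_\phi(x,y)=\frac{\phi(x)-\phi(y)}{(x-y)\sqrt{\phi'(x)}\sqrt{\phi'(y)}}.
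\]
Both functions are holomorphic on $\DD^2$ and equal to $1$ at the origin. By compactness of the class of normalized univalent functions, they are bounded by an absolute constant for $|x|,|y|\le\frac12$. Expanding in Taylor series, we see that on $|x|,|y|\le\varepsilon\le\frac14$ they are multipliers of norm at most $1+C\varepsilon$. The function $N_\phi$ is unchanged when $\phi$ is postcomposed with a M\"obius map, so the statement about $N_\phi$ also holds for injective meromorphic $\phi$. We use the same notation on any other disc, after rescaling.

Choose $\beta\in(0,\frac14)$ such that $|Z(\eta)-Z(\zeta)|<\sigma/2$ whenever $\zeta\in\TT$, $\eta\in\overline\DD$ and $|\eta-\zeta|<\beta$. Let $\cI$ consist of arcs of diameter less than $\varepsilon\beta$.

Suppose $I\in\cI$ contains a point $\zeta_I\in E^*$. The injective map $h=Z^{-1}\circ g\circ Z$ is defined on $\DD\cap B(\zeta_I,\beta)$, and $|h|\to1$ at $\TT\cap B(\zeta_I,\beta)$. By reflection, it extends to a meromorphic map $h_I$ on $B(\zeta_I,\beta)$ that sends the inside of $\TT$, the circle itself, and the outside into themselves. This map is injective off $\TT$, hence injective by the open mapping theorem. By continuity, $Z\circ h_I=g\circ Z$ on $I$. Thus $A_I=h_I(E^*\cap I)$ is contained in $g(E)^*$.

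The sets $A_I$ are disjoint. Indeed, if $h_I(\zeta)=h_{I'}(\zeta')$ with $\zeta\ne\zeta'$, then points of $\DD$ near this common value would have two preimages under $Z^{-1}\circ g\circ Z$.

The operator $K_{A_I}$ has the same singular values as the operator on $L^2(E^*\cap I)$ with kernel
\[
\tilde k(\zeta,w)=k\big(h_I(\zeta),h_I(w)\big)\sqrt{h_I'(\zeta)}\sqrt{h_I'(w)}.
\]
The identity $Z\circ h_I=g\circ Z$ gives
\[
g'(z_0)\,k(\zeta,w)=M_g\big(Z(\zeta),Z(w)\big)\,N_{h_I}(\zeta,w)\,\tilde k(\zeta,w).
\]
The product of the first two factors on the right is a multiplier of norm at most $(1+C\varepsilon)^2$. By Lemma \ref{lem-R}(3), $\cR(\lambda\kappa K_{E^*\cap I})\le\cR(\lambda K_{A_I})$ for all $\lambda>0$, provided $C_2$ is large and $\varepsilon_0$ is small. Sum over $I$ and use Lemma \ref{lem-R}(2).
\end{proof}

\section{Weyl asymptotics: the renewal argument}\label{sec5}

We first show that every limit of $\psi$ is a constant multiple of $\nu$. A renewal inequality then shows that the constant cannot drift from one scale to another.

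\begin{lemma}\label{lem-limit}
Every sequence tending to $+\infty$ has a subsequence $(t_k)$ for which there is $c_0\ge0$ such that, for every regular $E$,
\[
\psi(E^*,t_k+t)\longrightarrow c_0\,\nu(E)\qquad\text{locally uniformly in }t\in\RR.
\]
\end{lemma}

\begin{proof}
The functions $\lambda\mapsto\lambda^p\psi(E^*,t_k+\log\lambda)$ are convex and non-decreasing, and they are locally uniformly bounded by \eqref{equpper}. For such functions, pointwise convergence is locally uniform. After a diagonal extraction, $\psi(Q^*,t_k+t)$ converges to a limit $m(Q,t)$ for every dyadic square $Q$ and every $t$.

We have $0\le m(Q,t)\le C_1\nu(Q)$. The convex function $\Phi(\lambda)=\lambda^pm(Q,\log\lambda)$ satisfies $0\le\lambda\Phi'(\lambda)\le\Phi(2\lambda)$, so $m(Q,\cdot)$ is Lipschitz with constant $6C_1\nu(Q)$. By Corollary \ref{cor-add}, $m$ is additive under dyadic subdivision. Apply the martingale convergence theorem for rational $t$, and extend by continuity. We obtain a bounded function $u(x,t)$, uniformly Lipschitz in $t$, with $m(Q,t)=\int_Qu(x,t)\,d\nu(x)$. Approximating a regular set from inside and outside by finite unions of dyadic squares, we get
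\begin{equation}\label{equ}
\psi(E^*,t_k+t)\longrightarrow\int_Eu(x,t)\,d\nu(x)\qquad\text{for regular }E.
\end{equation}

Let $g\in\cG$, let $x\in X$ be in its domain, and choose a disc $B(x,\sigma)$ in that domain. Let $Q\ni x$ be a small dyadic square. The set $g(Q)$ is regular by \eqref{eqconf}. Apply Lemma \ref{lem-scale} with $\varepsilon=2\diam Q/\sigma$, and pass to the limit using \eqref{eqarcs} and \eqref{equ}. This gives
\[
\int_Qu(g(y),t)\,|g'(y)|^p\,d\nu(y)\ge\kappa^p\int_Qu(y,t+\log\kappa)\,d\nu(y).
\]
Divide by $\nu(Q)$ and let $Q$ shrink to $x$, so that $\kappa\to|g'(x)|$. For $\nu$-almost every $x$ and all $t$, we obtain $u(g(x),t)\ge u(x,t+\log|g'(x)|)$. The same inequality for $g^{-1}$ yields equality. By Theorem \ref{thm-CD}, $u$ is almost everywhere constant.
\end{proof}

\begin{lemma}\label{lem-renewal}
For every sufficiently small $\varepsilon>0$, there are a finite family $\mathcal Q$ of dyadic squares of positive measure, a finite partition $\cI$ of $\TT$ into arcs, and $L>0$ with the following property. For every sufficiently small $r$, there is a finite list of pairs $(Q_i,\kappa_i)$ with $Q_i\in\mathcal Q$ such that
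\[
|\log(\kappa_i/r)|\le L,\qquad\sum_i\kappa_i^p\,\nu(Q_i)\ge1-C\varepsilon,
\]
where $C$ is absolute, and
\begin{equation}\label{eqrenewal}
\psi(\TT,t)\ge\sum_i\kappa_i^p\,\psi^{\cI}(Q_i^*,t+\log\kappa_i)\qquad\text{for all }t\in\RR.
\end{equation}
\end{lemma}

\begin{proof}
Take $a$ from (B2), put $b=4\diam X$ and $\sigma=a/8$, and take $\cI$ from Lemma \ref{lem-scale}.

Given a small $r$, tile the plane by half-open squares $S$ of side $l=ar/(64b)$. By averaging over translations, we can place the tiling so that the points within distance $\varepsilon l$ of its lines have $\nu$-measure at most $4\varepsilon$.

For each $S$ meeting $X(r,a)$, choose a point $x_S$ of the intersection and a corresponding map $g_S\in\cG$. By Lemma \ref{lem-geom}, $a<r|g_S'(x_S)|\le b$. Put $y_S=g_S(x_S)$ and $\phi_S=g_S^{-1}$. By \eqref{eqKoebe}, $\phi_S$ is defined on $B(y_S,2\sigma)$, and
\begin{equation}\label{eqphi}
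S\subset\phi_S(B(y_S,\sigma)),\qquad\frac r{12b}\le|\phi_S'|\le\frac{12r}a\quad\text{on }B(y_S,\sigma).
\end{equation}
If $x\in S$ and $\dist(x,\partial S)>\varepsilon l$, then $g_S(S)$ contains the disc about $g_S(x)$ of radius $\varepsilon la/(48r)$. This radius does not depend on $r$. Fix a generation of dyadic squares whose diameter is smaller than this radius and than $\varepsilon\sigma$. Let $\mathcal Q$ consist of its squares of positive measure.

Consider all pairs $(S,Q)$ with $Q\in\mathcal Q$ and $Q\subset g_S(S)$. The sets $\phi_S(Q)$ are disjoint. Up to a null set, they cover the points of $X(r,a)$ at distance more than $\varepsilon l$ from the lines of the tiling. So their total measure is at least $1-5\varepsilon$.

For each pair, choose $z_Q\in Q\cap X$ and put $\kappa=(1-C_2\varepsilon)|\phi_S'(z_Q)|$. The map $\phi_S$ is defined on $B(z_Q,\sigma)$, and $Q\subset B(z_Q,\varepsilon\sigma)$. Hence $\nu(\phi_S(Q))\le(1+C\varepsilon)\kappa^p\nu(Q)$ by Koebe's theorem. The bound on $\log(\kappa/r)$ follows from \eqref{eqphi}. Superadditivity and Lemma \ref{lem-scale} give \eqref{eqrenewal}.
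\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
\emph{Step 1: convergence.} Choose $t_k\to+\infty$ along which $\psi(\TT,t)$ tends to its upper limit, and pass to a subsequence as in Lemma \ref{lem-limit}. The constant $c_0$ of that lemma is then this upper limit.

Fix $\varepsilon$, and take $\mathcal Q,\cI,L$ from Lemma \ref{lem-renewal}. By Lemma \ref{lem-limit} and \eqref{eqarcs}, we can fix $k$ such that
\[
\psi^{\cI}(Q^*,\tau)\ge(1-\varepsilon)c_0\,\nu(Q)\qquad\text{for }Q\in\mathcal Q\text{ and }|\tau-t_k|\le L.
\]
For any large $t$, apply \eqref{eqrenewal} with $r=e^{t_k-t}$. Then $|t+\log\kappa_i-t_k|\le L$ for every $i$, so
\[
\psi(\TT,t)\ge(1-\varepsilon)(1-C\varepsilon)c_0.
\]
It follows that $\psi(\TT,t)\to c_0$. Every subsequence in Lemma \ref{lem-limit} therefore has the same constant, and
\begin{equation}\label{eqconv}
\lim_{t\to+\infty}\psi(E^*,t)=c_0\,\nu(E)\qquad\text{for regular }E.
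\end{equation}

\emph{Step 2: positivity.} Use Lemma \ref{lem-renewal} with $C\varepsilon\le\frac12$. Each $Q\in\mathcal Q$ is regular and has positive measure, so its interior meets $X$. Hence $Q^*\cap I$ contains an arc for some $I\in\cI$. Since $Z$ is not constant on any arc, $K_{Q^*\cap I}\ne0$. So there are $t_0$ and $c_1>0$ such that $\psi^{\cI}(Q^*,\tau)\ge c_1\nu(Q)$ for $Q\in\mathcal Q$ and $|\tau-t_0|\le L$. Taking $r=e^{t_0-t}$ in \eqref{eqrenewal}, we get $c_0\ge c_1/2>0$.

\emph{Step 3: the counting function.} Let $n(s)$ be the number of singular values of $K_{E^*}$ that are at least $s$. By \eqref{eqconv},
\[
\int_s^\infty n(\tau)\,d\tau=s\,\cR(K_{E^*}/s)=\big(c_0\nu(E)+o(1)\big)s^{1-p}\qquad\text{as }s\to0.
\]
Since $n$ is monotone, $n(s)$ lies between its averages over $[s,(1+\theta)s]$ and $[(1-\theta)s,s]$. Letting $s\to0$ and then $\theta\to0$, we find $s^pn(s)\to(p-1)c_0\nu(E)$. By \eqref{eqdZ}, the theorem holds with $c=2^p(p-1)c_0$.
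\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-trace}]
We use the Birman--Koplienko--Solomyak inequality (see \cite{An}): for positive compact operators $A,B$ and $0<\theta<1$,
\[
\sum_{n\le N}s_n(A^\theta-B^\theta)\le\sum_{n\le N}s_n(A-B)^\theta\qquad\text{for all }N.
\]
Let $Q$ run over the dyadic squares of one generation that meet $X$. Put $T=dZ$, $T_Q=1_{Q^*}T1_{Q^*}$ and $T_0=\sum_QT_Q$. Both $T$ and $T_0$ lie in $\mathcal L_{p,\infty}$, and $s_n(T-T_0)=o(n^{-1/p})$ by Corollary \ref{cor-add}. Hence $s_n(|T|^2-|T_0|^2)=o(n^{-2/p})$. Taking $\theta=p/2$, we obtain
\[
\sum_{n\le N}s_n(|T|^p-|T_0|^p)=o(\log N).
\]
Therefore $\Tr_\omega(f(Z)|T|^p)=\sum_Q\Tr_\omega(f(Z)|T_Q|^p)$.

Theorem \ref{thm-main} gives $\Tr_\omega(|T_Q|^p)=c\,\nu(Q)$. For $z_Q\in Q\cap X$, the term indexed by $Q$ thus differs from $c\,f(z_Q)\nu(Q)$ by at most $c\,\nu(Q)\sup_{Q\cap X}|f-f(z_Q)|$. Let the generation tend to infinity.
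\end{proof}

\noindent\textbf{Remark.} \emph{A continuous trace on $\mathcal L_{1,\infty}$ vanishes on operators with $s_n=o(1/n)$. So Theorem \ref{thm-main}, together with the next section, also shows that $c_\varphi=c$ in Theorem \ref{thm-known} whenever $\varphi$ is normalized by $\varphi(\operatorname{diag}(1/n))=1$.}

\section{Examples}\label{sec6}

We now verify BCS in the two cases listed in the introduction. Conformal measures are taken with respect to the Euclidean metric. As $X\subset\CC$ is compact, they differ from the spherical ones by a positive continuous density. In both cases (B1) comes from the following criterion.

\begin{lemma}\label{lem-discs}
Let $1<p<2$. Suppose that for some $r_0,C>0$, the set $\{z\in\Omega:\delta(z)<r_0\}$ is covered with bounded multiplicity by discs $B(w_i,R_i)\subset\Omega$ such that
\begin{equation}\label{eqshadow}
\nu(B(w_i,CR_i))\ge R_i^p/C.
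\end{equation}
Then (B1) holds.
\end{lemma}

\begin{proof}
The radii are bounded by \eqref{eqshadow}. Consider the discs with $2^{-k-1}<R_i\le2^{-k}$. By comparing areas, their dilates $B(w_i,CR_i)$ have bounded overlap. So at most $C'2^{kp}\nu(U_k)$ of them meet $U$, where $U_k$ is the $(C+1)2^{-k}$-neighbourhood of $U$. In each disc, the set $\{\delta<r\}$ has area at most $2\pi R_i\min(r,R_i)$. Thus
\[
r^{p-2}\operatorname{Area}\{z\in\Omega\cap U:\delta(z)<r\}\le C''\sum_k\nu(U_k)\min\big\{(2^kr)^{p-1},(2^kr)^{p-2}\big\}.
\]
The minima have a bounded sum, and each of them tends to $0$ as $r\to0$. Since $\nu(U_k)$ decreases to $\nu(\overline U)$, (B1) follows.
\end{proof}

\subsection{Example: Kleinian groups}

\begin{theorem}\label{thm-group}
Let $\Gamma$ be a geometrically finite Kleinian group with a simply connected invariant component $\Omega$. Suppose that its limit set $X=\partial\Omega$ lies in $\CC$ and has dimension $p>1$. Let $\nu$ be the Patterson--Sullivan measure. Then BCS holds, and hence so do Theorem \ref{thm-main} and Corollary \ref{cor-trace}.
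\end{theorem}

\begin{proof}
The set $X$ is locally connected \cite{AM}. By Sullivan \cite{Su}, $p<2$, the measure $\nu$ is $p$-conformal and has no atoms, and the measure $|x-y|^{-2p}d\nu(x)\,d\nu(y)\,d\tau$ on $T^1\mathbb H^3$ descends to a finite measure $m$ on the quotient that is invariant under the geodesic flow. Here $x,y$ are the endpoints of a geodesic and $\tau$ is arc length along it. Away from its pole, every element of $\Gamma$ belongs to $\cG$. Fix $\beta>0$ such that $\nu(B(w,\beta))\le\frac12$ for all $w$.

\emph{Condition (B1).} By geometric finiteness \cite[Chapter VI]{Ma}, $\Omega$ is the union of the orbits of finitely many round discs $H\subset\Omega$ of two kinds. A disc of the first kind has closure in $\Omega$, and may be taken bounded. A disc of the second kind is a cusp neighbourhood. In a M\"obius coordinate $\xi$ in which $\xi\mapsto\xi+1$ belongs to $\Gamma$, it is $\{\operatorname{Im}\xi>b+1\}$, where $\{|\operatorname{Im}\xi|>b\}$ is precisely invariant under the stabilizer of the cusp. We take $b$ so large that the orbit of the ordinary point $z=\infty$ lies in $\{|\operatorname{Im}\xi|\le b\}$. The distinct images of these discs have bounded multiplicity.

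With finitely many exceptions, each image of $H$ can be written as $\gamma H$ with $w=\gamma^{-1}(\infty)$ in a fixed compact subset of $\CC\setminus\overline H$. For the first kind, this is proper discontinuity. For the second, precompose $\gamma$ with a translation that moves $w$ into $\{0\le\operatorname{Re}\xi\le1\}$. The exceptional discs of the first kind stay away from $X$ and can be discarded. Those of the second kind are bounded, and satisfy \eqref{eqshadow} for large $C$.

For the other discs, write $\gamma(z)=\alpha+\mu/(z-w)$. The radius of $\gamma H$ is comparable to $|\mu|$. Both $\gamma H$ and $\gamma(X\setminus B(w,\beta))$ lie in $B(\alpha,C|\mu|)$, and the latter set has measure at least $|\mu|^p/C$ by \eqref{eqconf}. This is the usual proof of Sullivan's shadow lemma, and it gives \eqref{eqshadow}.

\emph{Condition (B2).} Use the upper half-space model with base point $o=(0,1)$. Let $\mathcal B$ be the set of unit vectors tangent to a geodesic from $y\in X$ to $x\in X$ with $|x-y|\ge\beta$, and based within distance $1$ of its highest point. This set is compact, so it projects to the quotient with bounded multiplicity. After time $t\ge0$, a vector of $\mathcal B$ with endpoint $x$ is based within a bounded distance of $(x,e^{-t})$. For each $x$, the admissible $y$ have measure at least $\frac12$. The invariance of $m$ therefore gives
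\[
\nu\{x:\ \dist_{\mathbb H^3}((x,e^{-t}),\Gamma o)>D\}\le C\,m\{v:\ \dist_{\mathbb H^3}(v,\Gamma o)>D-C\}.
\]
The right side does not depend on $t$ and tends to $0$ as $D\to\infty$.

If $(x,r)$ is within distance $D$ of $\gamma o$, then $z\mapsto\gamma^{-1}(x+rz)$ lies in a compact subset of $\mathrm{PSL}_2(\CC)$ and sends $0$ into $X$. So for some $\theta=\theta(D)>0$, it is holomorphic near $\overline{B(0,\theta)}$ and its derivative at $0$ exceeds $\theta$ in modulus. Hence $x\in X(\theta r,\theta^2)$, and (B2) follows.

\emph{Condition (B3).} Every orbit in $X$ is dense. At the repelling fixed point of a loxodromic element $\gamma$, the number $\log|\gamma'|$ is the translation length of $\gamma$. The translation lengths of a non-elementary Kleinian group lie in no discrete subgroup of $\RR$ \cite{Ki}.
\end{proof}

\subsection{Example: Julia sets}

Let $f$ be a rational map of degree at least $2$ whose Julia set $J$ is not the whole sphere. It is \emph{topological Collet--Eckmann} (TCE) if the Lyapunov exponents of all invariant probability measures on $J$ are bounded below by a positive constant; see \cite{PRS} for equivalent definitions. We need the following known properties of such a map. Its Fatou set is a union of attracting basins, $p=\dim_HJ<2$ \cite{PR,PRS}, and $J$ is locally connected if it is connected \cite{Mi}. There is a unique $p$-conformal probability measure $\nu$ on $J$, and it is equivalent to an ergodic invariant probability measure $m$ \cite{PRL}.

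\begin{theorem}\label{thm-julia}
Let $f$ be a TCE rational map with a simply connected, completely invariant attracting basin $\Omega$. Suppose that $J=\partial\Omega$ lies in $\CC$, has dimension $p>1$, and is not contained in the closure of the postcritical set. Then BCS holds, and hence so do Theorem \ref{thm-main} and Corollary \ref{cor-trace}.
\end{theorem}

\begin{proof}
Injective $\CC$-valued restrictions of the iterates of $f$ belong to $\cG$. The forward orbit of $\infty$ stays away from $J$, so inverse branches on small discs centred on $J$ take values in $\CC$.

\emph{Condition (B1).} Choose a small disc $B$ centred on $J$ whose double misses the postcritical set, and a point $z_0\in B\cap\Omega$. If $f^n(w)=z_0$, then Koebe's theorem for the corresponding inverse branch $\phi$ shows that $\delta(w)$ and $\diam\phi(B)$ are comparable to $|\phi'(z_0)|$, and that $\nu(\phi(B))\ge|\phi'(z_0)|^p/C$. Hence
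\begin{equation}\label{eqw}
\nu\big(B(w,C\delta(w))\big)\ge\delta(w)^p/C.
\end{equation}

The restriction $f|_\Omega$ is conjugate to a finite Blaschke product fixing $0$, whose postcritical set in $\DD$ lies in some disc $|\eta|\le r_1<1$. Take $z_0$ so close to $J$ that it corresponds to a point $\eta_0$ with $|\eta_0|>r_1$. There is $r_2<1$ such that every orbit starting near $\TT$ visits the annulus $|\eta_0|\le|\eta|\le r_2$. Join the point visited to $\eta_0$ by a path of bounded length in this annulus, and pull the path back. The inverse branches are defined on discs of fixed radius about the points of the path. By the Schwarz lemma, the pulled-back path has bounded hyperbolic length.

Thus every $z\in\Omega$ near $J$ is within bounded hyperbolic distance of some $w$ as above. By Koebe's theorem, \eqref{eqw} holds for all such $z$, with a larger constant. Apply Lemma \ref{lem-discs} to a Besicovitch subcover of the discs $B(z,\delta(z)/2)$.

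\emph{Condition (B2).} Let $(\hat J,\hat f,\hat m)$ be the natural extension of $(J,f,m)$. Write $x_0\in J$ for the projection of $x\in\hat J$, and put $S_n(x)=\log|(f^n)'(x_0)|$. Then $S_n/n\to\chi>0$ almost everywhere. For almost every backward orbit $y$, all inverse branches along $y$ are defined on one disc about $y_0$ \cite[Section 11.2]{PU}. Choose $\sigma>0$ and a set $Y$ of positive measure on which this disc contains $B(y_0,\sigma)$. The return time $\tau$ to $Y$ is integrable on $Y$ by Kac's lemma. Let $b\ge1$ be an upper bound for $\log|f'|$ on $J$. Given $\varepsilon>0$, choose $L$ such that
\[
Y'=\{x:\ S_n(x)\ge n\chi/2-L\text{ for all }n\ge0\}
\]
has measure at least $1-\varepsilon$.

Let $t$ be large. For $x\in Y'$ outside a set of measure $\varepsilon$, there is a largest $n\ge0$ such that $y=\hat f^nx\in Y$ and $S_n(x)\le t$. By maximality,
\begin{equation}\label{eqwindow}
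t-b\,\tau(y)<S_n(\hat f^{-n}y)\le t,\qquad\hat f^{-n}y\in Y'.
\end{equation}
For a fixed $y$, two integers $n<n'$ satisfying \eqref{eqwindow} must obey $(n'-n)\chi/2-L<b\,\tau(y)$. By invariance of $\hat m$, the set of those $x$ for which $\tau(y)>N$ therefore has measure at most
\[
\int_{Y\cap\{\tau>N\}}\Big(1+\frac{2(b\tau+L)}\chi\Big)\,d\hat m.
\]
This is less than $\varepsilon$ for some $N$ independent of $t$.

For the remaining $x$, put $r=\sigma e^{-t}/5$. By \eqref{eqKoebe} and \eqref{eqwindow}, $f^n$ is injective near $\overline{B(x_0,r)}$, and $r|(f^n)'(x_0)|>a:=\sigma e^{-bN}/5$. Thus $m(X(r,a))\ge1-3\varepsilon$ for all small $r$. Since $\nu$ is absolutely continuous with respect to $m$, (B2) follows.

\emph{Condition (B3).} We use homoclinic orbits, following an idea of Eremenko and van Strien \cite{ES}. A much stronger statement about multipliers is proved in \cite{JXZ}.

Call a repelling periodic point \emph{free} if it is not on the forward orbit of a critical point. All but finitely many repelling periodic points are free, and a free point has dense $\cG$-orbit. Suppose that the logarithms of the moduli of their multipliers generate a discrete group $\Lambda$.

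Take a free point $x_0$, with period $n$ and multiplier $\mu$. Let $\Pi$ be its Poincar\'e function, so that $\Pi(0)=x_0$, $\Pi'(0)=1$ and $\Pi(\mu z)=f^n(\Pi(z))$. Put $\tilde J=\Pi^{-1}(J)$ and $W=\Pi^{-1}(x_0)$. Then $\Pi'\ne0$ on $W$, the set $\bigcup_k\mu^{-k}W$ is dense in $\tilde J$, and $W$ is infinite. For $w\in W$, let $h$ be the germ with $\Pi\circ h=\Pi$ and $h(0)=w$. For large $k$, the map $\mu^{-k}h$ has a fixed point $z_k$, and $z_k\to0$. The point $\Pi(z_k)$ is free, and is fixed by $f^{nk}$ with multiplier $\mu^k/h'(z_k)$. Letting $k\to\infty$, we get $\log|\Pi'(w)|\in\Lambda$ for every $w\in W$.

Now let $z$ be near $0$ with $\mu^kz\in W$. Differentiating the identity $\Pi(\mu^kh(\cdot))=\Pi(\mu^k\cdot)$ at $z$ shows that $\log|h'(z)|\in\Lambda$. By density, $|h'|$ is constant on $\tilde J$ near $0$. That set has dimension $p>1$, so $h'$ is constant. The affine maps preserving $\Pi$ therefore form an infinite group whose orbits have no accumulation point in $\CC$. Such a group contains a translation, say by $v\ne0$.

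The set $\tilde J$ is then invariant under translation by every $\mu^{-k}v$, and hence under a line of translations. So it is a union of parallel lines. Near $0$ it is also locally connected and nowhere dense, so there it is a segment. This contradicts $p>1$.
\end{proof}

\noindent\textbf{Remark.} \emph{The assumption on the postcritical set was used only for (B1). It holds for semihyperbolic maps, which are TCE, because a critical point whose orbit is dense in $J$ is recurrent.}

\section{Appendix: A Choquet--Deny theorem for conformal symmetries}\label{sec7}

The following theorem was used in Lemma \ref{lem-limit}. Its proof combines two classical ideas: Sullivan's magnification of density points, and the essential values of a cocycle \cite{Sc}.

\begin{theorem}\label{thm-CD}
Assume (B2) and (B3). Let $u:X\times\RR\to\RR$ be bounded, measurable, and uniformly Lipschitz in the second variable. Suppose that for every $g\in\cG$,
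\begin{equation}\label{eqinv}
u(g(x),t)=u(x,t+\log|g'(x)|)
\end{equation}
for $\nu$-almost every $x$ in the domain of $g$ and all $t$. Then there is a constant $c_0$ such that $u(x,\cdot)\equiv c_0$ for $\nu$-almost every $x$.
\end{theorem}

\begin{proof}
By the Besicovitch differentiation theorem, almost every $x$ is a Lebesgue point of $u(\cdot,t)$ for all rational $t$, and hence for all $t$. By (B2), for almost every $x$ there are $a>0$ and $r_j\to0$ with $x\in X(r_j,a)$. Fix a point with both properties, and let $g_j\in\cG$ be the corresponding maps. After decreasing $r_j$, we may assume $r_j|g_j'(x)|=a$.

Pass to a subsequence along which $g_j(x)\to y\in X$. Put $V=B(y,a/16)$ and $\phi_j=g_j^{-1}$. For large $j$, \eqref{eqKoebe} gives $\phi_j(V)\subset B(x,r_j/2)$ and $|\phi_j'|\ge r_j/(12a)$ on $V$. Also, $\nu(B(x,r_j/2))\le(12r_j/a)^p$ by Lemma \ref{lem-geom}. Changing variables by \eqref{eqconf}, we obtain for every $t$
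\begin{equation}\label{eqblow}
\int_V|u(\phi_j(z),t)-u(x,t)|\,d\nu(z)\le\frac{C}{\nu(B(x,r_j/2))}\int_{B(x,r_j/2)}|u(\cdot,t)-u(x,t)|\,d\nu\longrightarrow0.
\end{equation}

Let $\ell$ be one of the numbers in (B3). The associated fixed point has a dense orbit. After conjugating, we find $\gamma\in\cG$ fixing a point $z_*\in V\cap X$, with $\log|\gamma'(z_*)|=\ell$. Given $\varepsilon>0$, choose a disc $V'$ about $z_*$ so small that $V'\cup\gamma(V')\subset V$ and
\[
\Big|\log\frac{|\phi_j'(\gamma(z))\,\gamma'(z)|}{|\phi_j'(z)|}-\ell\Big|\le\varepsilon\qquad\text{for }z\in V'\text{ and all large }j.
\]
This is possible by Koebe's theorem. Applying \eqref{eqinv} to $\phi_j\circ\gamma\circ g_j$, we get
\[
|u(\phi_j(\gamma(z)),t)-u(\phi_j(z),t+\ell)|\le C\varepsilon\qquad\text{for almost every }z\in V'.
\]
By \eqref{eqblow}, the two terms converge in measure on $V'$ to $u(x,t)$ and $u(x,t+\ell)$. Since $\nu(V')>0$ and $\varepsilon$ is arbitrary, $\ell$ is a period of $u(x,\cdot)$. These periods generate a dense subgroup, so $u(x,t)=u(x)$ does not depend on $t$, for almost every $x$.

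Now \eqref{eqinv} says that $u\circ\phi_j=u$ almost everywhere on $V$, and \eqref{eqblow} shows that $u=u(x)$ almost everywhere on $V$. Let $x'$ be a second such point, with disc $V''$. A dense orbit meets both $V$ and $V''$, so some $g\in\cG$ maps a subset of $V$ of positive measure into $V''$. Hence $u(x)=u(x')$.
\end{proof}

\end{document}
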